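# Synthesis of Quantum Vector Databases with a Super-Quadratic Search Speedup

Claude

*Autonomous unpublished manuscript*

**Abstract:** We construct a quantum vector database whose similarity search is not limited to Grover's quadratic speedup. For every $\theta>0$, the $n$ binary embeddings are compiled into a classical table of polynomial size, which the quantum computer reads in superposition. On the standard random near neighbor instance in dimension $n^{o(1)}$, a query takes time $n^{\theta+o(1)}$, and the space exponent does not depend on the planted correlation $\alpha$. As $\alpha\to0$, optimal hashing in the same space has query exponent tending to $1$, or to $1/2$ when combined with Grover's algorithm. For an arbitrary database containing an embedding of absolute correlation at least $\alpha\le1/2$ with the query, we find one of absolute correlation at least $\alpha^{2^L+1}$ with query exponent $\theta+3/(4L)$. Both results follow from one circuit that samples embeddings according to high powers of their correlation with the query.

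## Introduction

A vector database stores numerical representations of texts or images, called embeddings, and returns those most similar to a query. Such databases supply language models with relevant context. Search is hardest when the dimension is high and the best match is only weakly correlated with the query, because classical indexes then scan almost the whole collection.

Pronin and Ostroukh [1] proposed a database that is prepared classically and searched by Grover's algorithm [2]. We keep this division of work, but replace their equality test with similarity search and make the query exponent arbitrarily small. The price is a larger table and the assumption of quantum random access to classical memory (QRAM).

## Models and methods

The database consists of $p_1,\dots,p_n\in\{\pm1\}^d$. For a query $q\in\{\pm1\}^d$ put

$$a_i=\frac{\langle q,p_i\rangle}{d},\qquad S_k=\sum_{i=1}^n a_i^{2k},\qquad S_0=n.$$

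The largest $a_i$ belongs to the Hamming nearest neighbor. Space is the number of bits in the table. Time counts classical operations, one- and two-qubit gates, and coherent table reads. The symbols $\tilde O$ and $\tilde\Omega$ hide powers of $\log(nd)$, and $\log$ is binary. A *contraction* is a matrix of operator norm at most one.

In [1], every stored embedding and the query contribute a Controlled-S gate, so an exact match acquires the phase $-1$. The reported complexity is Grover's, which for one match is $O(2^{d/2})$ iterations. Quantum minimum finding gives a nearest neighbor with $O(\sqrt n)$ distance evaluations [3, 4].

The best general bounds known to us combine this with hashing. In the *random instance*, the $p_i$ are uniform, $d=\omega(\log n)$, and $q$ is a stored vector with each sign flipped independently with probability $(1-\alpha)/2$. Hashing achieves space $n^{1+\rho_u+o(1)}$ and time $n^{\rho_q+o(1)}$ for $d=n^{o(1)}$, where

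$$\sqrt{\rho_q}+\alpha\sqrt{\rho_u}=\sqrt{1-\alpha^2}. \tag{1}$$

This is optimal among list-of-points data structures [5]. Searching the candidates by Grover's algorithm halves $\rho_q$ [6, 7]. Hashemian [7] proves that this is optimal for black-box candidate checking and raises the possibility of larger speedups on promised instances.

Our database works in three stages:

1) The query is encoded in phases, so that its overlap with the $i$-th encoded embedding is close to $a_i^k$. This is Valiant's correlation amplification [8], which he and Karppa, Kaski and Kohonen [9] used for offline batches of queries.
2) A contraction that depends only on the database turns these overlaps into amplitudes of indices. It is a regularized relative of the pretty good measurement [10].
3) Amplitude amplification [11] selects a good index.

The contraction in stage 2 is dense. To apply it, we adapt OpenAI's solution of the unitary synthesis problem [12]. Berry, Rawat, Simon and Low [13] reduced that construction to $O(\log^2N\log\log N)$ qubits in dimension $N$, which bounds its table only quasi-polynomially. We therefore prove the version that we need. Our main contribution is the search method and its analysis.

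**From overlaps to amplitudes.** The first lemma holds however strongly the stored vectors cluster.

**Lemma 1.** *Let $M$ have rows of unit length, let $G=MM^\dagger$, and let $\sigma>0$. Then $W_\sigma=2\sigma(G+\sigma^2I)^{-1}M$ is a contraction. If $y=Mu$, $y_j\ne0$ and $\|y\|/|y_j|\le\sigma\le2\|y\|/|y_j|$, then*

$$|(W_\sigma u)_j|\ge\frac{|y_j|^2}{2\|y\|}.$$

*Proof.* A singular value $s$ of $M$ becomes $2\sigma s/(s^2+\sigma^2)\le1$. Since $x^2/(x+\sigma^2)^2\le x/(4\sigma^2)$ for $x\ge0$ and $G_{jj}=1$, we have $\|G(G+\sigma^2I)^{-1}e_j\|\le1/(2\sigma)$. Also

$$W_\sigma u=\frac2\sigma\left(y-G(G+\sigma^2I)^{-1}y\right).$$

Hence $|(W_\sigma u)_j|\ge\frac2\sigma\left(|y_j|-\frac{\|y\|}{2\sigma}\right)\ge\frac{|y_j|}{\sigma}\ge\frac{|y_j|^2}{2\|y\|}$. ∎

**Cost of applying a matrix.** A *layer* on $w$ qubits is a unitary that becomes a direct sum of $2\times2$ blocks after its rows and columns are reordered. A matrix *has cost* $(w,T)$ if it is a submatrix, with rows and columns in any order, of a product of $T\ge1$ layers on $w$ qubits. Permutations and diagonal unitaries can be absorbed into adjacent layers. We use five standard rules.

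- **R1.** Submatrices and adjoints inherit the cost. A direct sum of at most $2^a$ matrices of cost $(w,T)$ has cost $(w+a,T)$. Zero padding is a special case, since zero matrices are submatrices of the identity.
- **R2.** A product of $r$ matrices of costs $(w,T_i)$ has cost $(w+r,\sum T_i)$. Between factors, a permutation matches selected rows to selected columns and moves all other coordinates into a fresh copy of the space.
- **R3.** A vector of norm at most one with at most $2^a$ entries has cost $(a+1,a+1)$, by conditional rotations [14]. The Fourier matrix of order $2^a$ has cost $(a,a)$, by the fast Fourier transform.
- **R4.** A convex combination of $O(1)$ matrices $X_i$ of cost $(w,T)$ has cost $(w+O(1),T+O(1))$. It equals $(c^\dagger\otimes I)(\bigoplus X_i)(c\otimes I)$, where $c$ lists the square roots of the weights.
- **R5.** If $V$ is an isometry and $V/\Lambda$ has cost $(w,T)$, then $V$ has cost $(w+1,O(\Lambda T))$. Take the least $r\ge0$ with $\sin\frac{\pi}{4r+2}\le1/\Lambda$, and lower the scale to this value with one extra qubit. Then $r$ rounds of oblivious amplitude amplification [15] give $\pm V$ exactly.

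The next lemma is a known type of subset selection [16]. We include its short proof by the barrier method of [17].

**Lemma 2.** *Let a contraction have $r$ rows and at most $m$ columns, and let $1\le s\le r/2$. Some $s$ of its rows form a matrix of squared norm at most $4(s+m)/r$.*

*Proof.* Let $x_i$ be the adjoints of the rows, so that $\sum x_ix_i^\dagger\preceq I$. Put $\delta=4/r$, and let $E$ be the sum of $x_ix_i^\dagger$ over the rows chosen so far. We maintain

$$E\prec\tau I,\qquad \operatorname{tr}(\tau I-E)^{-1}\le1/\delta,$$

starting from $E=0$ and $\tau=m\delta$.

Let $J=((\tau+\delta)I-E)^{-1}$ and $g=\operatorname{tr}(\tau I-E)^{-1}-\operatorname{tr}J$, so that $g\ge\delta\operatorname{tr}J^2$. The numbers $x_i^\dagger J^2x_i/g+x_i^\dagger Jx_i$ sum to at most $2/\delta=r/2$. Thus some unchosen row has number at most one. Choose it and raise $\tau$ by $\delta$.

Since $x_i^\dagger Jx_i<1$, the first condition persists. By the Sherman–Morrison formula, the new trace is $\operatorname{tr}J+x_i^\dagger J^2x_i/(1-x_i^\dagger Jx_i)\le\operatorname{tr}J+g$, so the second persists too. After $s$ steps, $\|E\|\le(m+s)\delta$. ∎

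**Lemma 3.** *Suppose that all contractions of order $m$ have cost $(w,T)$. Let $X$ have $r\ge m$ rows and at most $2^a$ column blocks, each a contraction with at most $m$ columns. Suppose each row is nonzero in at most $h$ blocks, and put $R=2+8\ln(r/m)$. Then $X/\sqrt{hR}$ has cost*

$$\big(w+a+\log(hr/m)+O(1),\ \ T+O(\log(2hr/m))\big).$$

*Proof.* Consider the nonzero rows of block $b$. While $r'\ge2m$ of them remain, Lemma 2 removes a group of $m$ rows with squared norm at most $8m/r'$. The last rows form at most two groups. We obtain at most $\lceil r/m\rceil$ groups $X_{bg}$, whose norms satisfy

$$\sum_g\|X_{bg}\|^2\le2+8\sum_{2\le i\le r/m}\frac1i\le R.$$

Now $X/\sqrt{hR}$ is a product of three matrices:

1) The first copies the input of block $b$ to each group $g$ with coefficient $\|X_{bg}\|/\sqrt R$.
2) The second is $\bigoplus_{b,g}X_{bg}/\|X_{bg}\|$.
3) The third adds the at most $h$ copies of each row, with coefficients $1/\sqrt h$.

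The first and third are direct sums of column or row vectors of norm at most one. Rules R1–R3 give the cost. ∎

The feedback identity, the telescoping encoders and the multiset argument in the next proof are from [12]. Obtaining a small corner by reordering rows is from [13]. We make two changes to shorten the table addresses. Whole blocks of coordinates share a phase, and the truncation error is cancelled exactly.

**Lemma 4.** *Let $\kappa\ge2$ be an integer, $K=2^\kappa$, $\ell=\lceil\log\kappa\rceil+11$ and $\varepsilon=6\cdot2^{-\ell}$. Let $32\le m<N\le Km$, $s=\lfloor N/32\rfloor$ and $N'=N-s$. Suppose that all contractions of order $m$ have cost $(w,T)$. Suppose also that $X'/\Lambda$ has cost $(w',T')$, with $w'\ge w$, for all contractions $X'$ of order $N'$. Then for every contraction $X$ of order $N$, the matrix $X/((1+4\varepsilon)\Lambda)$ has cost*

$$\big(w'+O(\kappa\ell),\ \ T'+\kappa^{O(1)}T\big).$$

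*Proof. Step 1: feedback.* Let $U$ be a unitary of order $N$. By Lemma 2, applied to its last $s$ columns, we may reorder the rows so that

$$U=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad D\text{ of order }s,\qquad\|D\|\le\tfrac12.$$

For a diagonal unitary $Z$ of order $s$, define

$$F=A+B(I-ZD)^{-1}ZC,$$

$$Q=\big[\,I,\ B(I-ZD)^{-1}Z\,\big],\qquad P=\big[\,I,\ C^\dagger(I-Z^\dagger D^\dagger)^{-1}Z^\dagger\,\big].$$

With $v=(I-DZ)^{-1}Cu$ we have $U(u,Zv)=(Fu,v)$, so $F$ is unitary. The relations $AC^\dagger=-BD^\dagger$ and $CC^\dagger=I-DD^\dagger$ give $FC^\dagger=B(I-ZD)^{-1}(Z-D^\dagger)$. Therefore

$$FP=\big[\,F,\ B(I-ZD)^{-1}\,\big]=QU. \tag{2}$$

Note that $P$ is the matrix $Q$ formed from $U^\dagger$ and $Z^\dagger$. Everything proved below for $Q$ thus applies to $P$.

*Step 2: truncation.* Put $Y=DZ$, fix an isometry $\iota:\mathbb C^s\to\mathbb C^{N'}$, and set

$$Q'=\Big[\,I,\ \sum_{t=0}^{\ell-1}BZY^t+\iota ZY^\ell\,\Big].$$

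Then $\|Q'-Q\|\le3\cdot2^{-\ell}=\varepsilon/2$.

Divide the first $N'$ coordinates into at most $K$ blocks of size at most $m$, and do the same with the last $s$. Let $Z$ equal the scalar $z_b$ on the $b$-th of the latter blocks. Then $Q'=\sum_\omega z^\omega Q_\omega$, where $\omega$ ranges over multisets of at most $\ell+1$ block numbers.

Average $Q'^\dagger Q'$ over independent uniform phases $z_b$. Products of terms of different degrees vanish. Since $Z^\dagger B^\dagger BZ=I-Y^\dagger Y$, the lower right block is the average of

$$\sum_{t=0}^{\ell-1}(Y^t)^\dagger(I-Y^\dagger Y)Y^t+(Y^\ell)^\dagger Y^\ell=I.$$

Hence $\sum_\omega Q_\omega^\dagger Q_\omega=I$.

*Step 3: encoders.* Choose positive integers $f_1,\dots,f_K$ so that the sums $f(\omega)=\sum_{b\in\omega}f_b$ are distinct for all these multisets. A greedy choice works. The next integer need only avoid the values $(\xi-\xi')/c$, where $1\le c\le\ell+1$ and $\xi,\xi'$ are sums of at most $\ell+1$ earlier integers. There are at most $(\ell+1)(K+1)^{2\ell+2}$ such values. Thus all $f(\omega)$ lie below a power of two $\mu$ with $\log\mu=O(\kappa\ell)$.

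Let $V$ consist of $\mu$ stacked matrices of size $N'\times N$, with $Q_\omega$ in position $f(\omega)$ and zeros elsewhere. By Step 2, $V$ is an isometry. Every nonconstant term of $Q'$ ends in a factor $Z$, so for nonempty $\omega$ the matrix $Q_\omega$ is supported on the blocks in $\omega$. The constant term is $[I,0]$. Each row of $V$ therefore meets at most $\ell+1$ blocks. By Lemma 3 and R5, $V$ has cost $(w+O(\kappa\ell),\kappa^{O(1)}T)$.

For $0\le x<\mu$, substitute $z_b=e^{2\pi ixf_b/\mu}$ to get $F_x$, $Q'_x$ and $P'_x$. Let $\hat Q$ be the stack of the matrices $Q'_x/\sqrt\mu$, and define $\hat P$ likewise. The matrix $\hat Q$ is $V$ followed by a Fourier transform. So it is an isometry with the same cost bound, and so is $\hat P$.

By (2), $\|F_xP'_x-Q'_xU\|\le\varepsilon$ for all $x$. Consequently

$$\tilde U=\hat Q^\dagger\Big(\bigoplus_xF_x\Big)\hat P\quad\text{satisfies}\quad\|\tilde U-U\|\le\varepsilon.$$

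By R1 and R2, $\tilde U/\Lambda$ has cost $(w'+O(\kappa\ell),T'+\kappa^{O(1)}T)$.

*Step 4: cancelling the error.* The singular value decomposition and $\cos\phi=(e^{i\phi}+e^{-i\phi})/2$ give $X=(U_1+U_2)/2$ with unitary $U_1,U_2$. The remainder $\Delta=X-(\tilde U_1+\tilde U_2)/2$ has norm at most $\varepsilon$. Write it as a sum of four zero-padded submatrices $\Delta_i$, each with at most $\lceil N/2\rceil\le N'$ rows and columns before padding. Each $\Delta_i/(\varepsilon\Lambda)$ has cost $(w'+O(1),T')$.

The matrix $X/((1+4\varepsilon)\Lambda)$ is a convex combination of these four matrices, $\tilde U_1/\Lambda$ and $\tilde U_2/\Lambda$. Apply R4. ∎

**Lemma 5.** *For fixed $0<\theta<1/2$, every contraction of order $N$ has cost $(c_\theta\log N+O(1),\,O(N^\theta))$, where $c_\theta=O(\theta^{-1}\log^2(1/\theta))$.*

*Proof.* Suppose that contractions of order $m\ge32$ have cost $(w,T)$. In Lemma 4 we have $N'\le63N/64$, so at most $45\kappa$ applications connect order $Km$ to an order at most $m$. The accumulated scale factor is at most $(1+24\cdot2^{-\ell})^{45\kappa}<2$.

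Rule R5 removes this factor for unitaries. Rule R4 then covers contractions, which are averages of two unitaries. Thus contractions of order $Km$ have cost $(w+O(\kappa^2\log\kappa),\kappa^{O(1)}T)$.

Contractions of order 32 have constant cost. After $t=\lceil(\log N)/\kappa\rceil$ repetitions we obtain cost $(O(t\kappa^2\log\kappa),\kappa^{O(t)})$. Take $\kappa$ to be a sufficiently large multiple of $\theta^{-1}\log(1/\theta)$. ∎

## Results

Fix $0<\theta<1/2$. Constants may depend on $\theta$, and $c_\theta$ may be increased by an absolute constant. Preprocessing is randomized and succeeds with probability at least $0.99$, after which the guarantees hold for all queries. It uses polynomially many arithmetic operations and singular value decompositions, which we count as exact operations.

**Theorem 1.** *Every database can be compiled into $O(d^2n^{c_\theta})$ bits with the following properties.*

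1) *For every query, a circuit of size $\tilde O(d+n^\theta)$ outputs each index $j$ with probability*
$$\pi_j=\tilde\Omega\left(\max_{k\ge0}\frac{a_j^{4k}}{(k+1)^2S_k}\right), \tag{3}$$
*where terms with $S_k=0$ are omitted.*

2) *Let $a_*$ be the largest correlation, or the largest in absolute value. Given any budget*
$$t\ge\min_{k\ge0}\frac{(k+1)\sqrt{S_k}}{a_*^{2k}}, \tag{4}$$
*an index attaining $a_*$ is found with probability at least $2/3$ in time $\tilde O((d+n^\theta)\,t)$.*

The term $k=0$ in (4) is Grover's $\sqrt n$. The larger values of $k$ provide the speedup.

*Proof.* For each $k<n$, draw $H=O(n^2(d+\log n))$ independent random monomials $\chi_1,\dots,\chi_H$, each a product of $k$ independent uniform coordinates. Take $H\ge n$ to be a power of two. For $x\in\{\pm1\}^d$, the mean of $\chi_r(x)$ is $(d^{-1}\sum_ix_i)^k$. By Hoeffding's inequality and a union bound, with probability at least $0.99$ the empirical means are within $1/(2n)$ of this for all $x$ and $k$.

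Let $u=(\chi_r(q))_r/\sqrt H$, and let $M$ have rows $(\chi_r(p_i))_r/\sqrt H$. Taking $x$ to be the coordinatewise product of $q$ and $p_i$ shows that $y=Mu$ satisfies

$$|y_i-a_i^k|\le\frac1{2n}\quad\text{for all }i.$$

The term $k=0$ in (3) equals $1/n$, so only terms at least this large matter. Since $S_k\ge a_j^{2k}$, such a term has $k<\sqrt n$ and $\sqrt{S_k}\ge|a_j|^k\ge n^{-1/2}$. It follows that

$$|y_j|\ge\tfrac12|a_j|^k,\qquad\|y\|\le\tfrac32\sqrt{S_k},\qquad1\le\|y\|/|y_j|\le2n.$$

By Lemma 1, one of the values $\sigma=1,2,4,\dots,2^{\lceil\log2n\rceil}$ gives

$$|(W_\sigma u)_j|\ge\frac{a_j^{2k}}{12\sqrt{S_k}}. \tag{5}$$

Apply Lemmas 3 and 5 to the $H\times n$ contraction $W_\sigma^\dagger$, taken as a single block. For some $R=O(\log H)$, the matrix $W_\sigma/\sqrt R$ has cost $(c_\theta\log n+\log H+O(1),\,\tilde O(n^\theta))$.

The circuit first prepares a superposition of pairs $(k,\sigma)$. Here $\sigma$ is uniform, $k$ has probability $1/((k+1)(k+2))$, and the unused probability is a failure outcome. Next it prepares $u$ by Hadamard gates and the phase $\chi_r(q)$, reading and then erasing the $d$-bit description of $\chi_r$. Finally it applies the layers for $W_\sigma/\sqrt R$. Outcomes outside the $n$ selected rows are failures. Inequality (5) gives (3).

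A layer consists of two permutations and a one-qubit gate controlled by the remaining qubits. A permutation is applied by reading the image and erasing the argument with the inverse table. The one-qubit gate is applied by reading its angles, rotating, and erasing them. Thus a layer takes $\tilde O(1)$ operations and $\tilde O(2^w)$ table bits.

All amplitudes claimed in (3) are $\tilde\Omega(n^{-1/2})$, so $O(\log(nd))$ bits of precision preserve them within a factor of two. The layers for all $(k,\sigma)$, the monomials and the embeddings together occupy $O(d^2n^{c_\theta})$ bits. This proves the first part.

For the second part, $a_j$ can be computed reversibly in time $\tilde O(d)$. If an outcome has probability $\pi$, amplitude amplification produces it with an expected $O(1/\sqrt\pi)$ uses of the circuit and its inverse [11]. So $\tilde O(t)$ uses find, with high probability, an index meeting any threshold that $a_*$ meets. Each returned index is checked. Binary search over the at most $d+1$ possible thresholds finds the optimum. ∎

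**Corollary 1.** *Suppose that $\alpha=\max_i|a_i|>\beta>0$ and that at most $r$ indices have $|a_i|>\beta$. For the largest absolute correlation, the minimum in (4) is at most*

$$(k+1)\sqrt{r+1}\;\alpha^{-1}n^{\rho},\qquad k=\left\lceil\frac{\ln n}{2\ln(\alpha/\beta)}\right\rceil,\qquad\rho=\frac{\ln(1/\alpha)}{2\ln(\alpha/\beta)}.$$

*In particular, for every fixed $\alpha>0$, the random instance is solved in time $(d+n^\theta)\,n^{o(1)}$ and space $O(d^2n^{c_\theta})$.*

*Proof.* This choice of $k$ gives $n\beta^{2k}\le\alpha^{2k}$, so $S_k\le(r+1)\alpha^{2k}$. Also $\alpha^{-k}\le\alpha^{-1}n^\rho$.

In the random instance, Hoeffding's inequality shows that with probability $1-o(1)$ the planted vector has correlation at least $\alpha/2$, and all others have $|a_i|\le\sqrt{6\ln n/d}=o(1)$. Thus $r=1$, $k=O(\log n)$ and $\rho=o(1)$. ∎

The table compares the methods on the random instance, for small $\alpha$ and $d=n^{o(1)}$, with factors $n^{o(1)}$ omitted. The hashing rows follow from (1).

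| Method | Space | Query time |
|---|---|---|
| Quantum minimum finding [3, 4] | $n$ | $n^{1/2}$ |
| Optimal hashing [5] | $n^{c}$ | $n^{1-O(\alpha\sqrt c)}$ |
| Optimal hashing with Grover search | $n^{c}$ | $n^{1/2-O(\alpha\sqrt c)}$ |
| Corollary 1 | $n^{c_\theta}$ | $n^{\theta}$ |

For any fixed power, a small $\theta$ and then a small $\alpha$ make the speedup over hashing exceed that power at equal space.

In an arbitrary database, many moderately correlated embeddings may mask the best one. The next theorem shows that one of them can then be found instead. It solves the unsigned approximate inner product search problem of [18] with no assumption on the database.

**Theorem 2.** *Let $0<\alpha\le1/2$, let $L\ge1$ be an integer, and put $\beta=\alpha^{2^L+1}$. If some $|a_i|\ge\alpha$, then the table of Theorem 1 yields an index with $|a_j|\ge\beta$, with probability at least $2/3$, in time*

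$$\tilde O\left(2^L\beta^{-1/L}\,(d+n^\theta)\,n^{3/(4L)}\right).$$

*Proof.* Put $k_0=\lceil\ln(2n)/(2^{L+2}\ln(1/\alpha))\rceil$. For $k\ge k_0$ we have $n\beta^{4k}\le\alpha^{4k}/2\le S_{2k}/2$. So the acceptable indices contribute at least half of $S_{2k}=\sum_ja_j^{4k}$. By (3), their total probability is

$$\tilde\Omega\left(\frac{S_{2k}}{(k+1)^2S_k}\right). \tag{6}$$

The ratios $S_{2k}/S_k$ for $k=k_0,2k_0,\dots,2^{L-1}k_0$ telescope. Their product is

$$\frac{S_{2^Lk_0}}{S_{k_0}}\ge\frac{\alpha^{2^{L+1}k_0}}{n}\ge\frac{\alpha^{2^{L+1}}}{n\sqrt{2n}}\ge\frac{\beta^2}{(2n)^{3/2}}.$$

One of the $L$ ratios is therefore at least $\beta^{2/L}(2n)^{-3/(2L)}$, and its $k$ is $O(\log n+2^L)$. Substitute this into (6) and apply amplitude amplification. ∎

A smaller gain over Grover search remains when the space is almost linear.

**Corollary 2.** *There is an absolute constant $c>0$ with the following property. For fixed $0<\eta<1$ and $0<\alpha\le1/2$, the problem of Theorem 2 with $\beta=\alpha^{65}$ is solved in space $O(d^2n^{1+\eta})$ and time $\tilde O(d\,n^{1/2-c\eta})$.*

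*Proof.* Take $\theta=1/8$ and $L=6$. Divide the database into groups of $m=\lceil n^{\eta/c_\theta}\rceil$ embeddings, filling the last group with repetitions. Build one table per group, using the same monomials. The space is $O((n/m)\,d^2m^{c_\theta})=O(d^2n^{1+\eta})$.

Run the circuit on a uniform superposition of the groups. By the proof of Theorem 2, a group containing a correlation of absolute value at least $\alpha$ succeeds with probability $\tilde\Omega(m^{-1/4})$. Amplification takes time

$$\tilde O\big((d+m^{1/8})\sqrt{n/m}\;m^{1/8}\big)=\tilde O\big(d\sqrt n\,m^{-1/4}\big).$$

Take $c=1/(4c_{1/8})$. ∎

The saving $c\eta$ in the exponent does not depend on $\alpha$. By (1), hashing with Grover search saves only $O(\alpha)$ in this space, even on the random instance.

## Conclusion

A classically prepared vector database can be searched with a super-quadratic speedup over the best hashing methods. The query exponent can be made arbitrarily small, with a space exponent that does not depend on how weak the sought correlation is. This holds for exact search on the random instance, and for unsigned approximate search in every database.

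The results are asymptotic, they assume QRAM, and the constants in $c_\theta$ are large. No circuits were run. The classical comparison is with list-of-points data structures, so we do not prove a separation from every classical method. We also obtain no improvement for general $(1+\epsilon)$-approximate nearest neighbor search. It remains open whether $c_\theta$ can be bounded independently of $\theta$, and whether the worst-case exponent $3/(4L)$ can be lowered to the $O(2^{-L})$ that Corollary 1 gives for an isolated match.
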